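# The Néron–Severi lattice and the endomorphism field of a K3 surface in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the geometric Néron–Severi lattice of a K3 surface over a number field, and the Hodge endomorphisms of its transcendental lattice, can be computed from equations by a deterministic algorithm in polynomial time. The degree of the surface and the number field are part of the input. The algorithm approximates periods and reduces a lattice. Its correctness rests on a bound for the Faltings height of the Kuga–Satake variety which is polynomial in the length of the equations, uniformly in the degree.

**Contents.** 1. Introduction. 2. Equations, cocycles, and bad primes. 3. Periods. 4. Kuga–Satake varieties. 5. The height of the Kuga–Satake variety. 6. Hecke correspondences and a Liouville inequality. 7. The Néron–Severi lattice and the endomorphism field. A. Lemmas on numerical integration.

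## 1. Introduction

A K3 surface $X$ over a number field $K\subset\mathbb C$ carries a regular 2-form $\omega\neq0$, unique up to a scalar. By the theorem of Lefschetz, its geometric Néron–Severi lattice is
$$\mathrm{NS}(X)=\{\gamma\in H^2(X(\mathbb C),\mathbb Z)\mid \gamma\cdot\omega=0\}.$$
The rank of $\mathrm{NS}(X)$ is the Picard number, and its orthogonal complement $T(X)$ is the transcendental lattice. The Hodge endomorphisms of $T(X)_{\mathbb Q}$ form a field $E$. It is totally real or CM, and it determines the Mumford–Tate group [Za].

The problem of computing the Picard number from equations goes back to Shioda (see [Ch, Question 2]). Reduction modulo primes gives upper bounds, as in van Luijk's work [vL]. Charles [Ch] turned this into an algorithm which terminates if the Hodge conjecture holds for $X\times X$; a proof of that case has recently been announced [OA]. The algorithms of Simpson [Si] and of Poonen, Testa, and van Luijk [PTL] terminate unconditionally for K3 surfaces. These three algorithms search for cycles until a lower and an upper bound meet, and they come with no estimate of the running time. For surfaces of degree 2, Hassett, Kresch, and Tschinkel [HKT] obtain a running time which is bounded a priori, by making the Kuga–Satake construction effective.

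In practice one follows Lairez and Sertöz [LS1] and applies lattice reduction to approximate periods. To make this a proven and fast method, three things are needed:

* (P1) The periods can be approximated quickly.
* (P2) The integer relations between them are generated by small ones.
* (P3) A small relation which holds to high precision holds exactly.

For quartics, Lairez and Sertöz [LS2] prove a version of (P3). The number of digits it requires is exponential in the size of the relation, and they conjecture that the numerical approach can be made asymptotically faster. To our knowledge, no polynomial bound was known for the cost of computing the Picard number, even for quartics over $\mathbb Q$. We prove the following.

**Main Theorem 7.4.** *Fix $r\ge3$. There are a constant $c$ and a deterministic algorithm with the following property. Given a number field $K\subset\mathbb C$ and equations of a K3 surface $X\subset\mathbb P^r_K$, of total length $N$, the algorithm computes in at most $N^c$ bit operations*

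1. *the Gram matrix of a basis of $H^2(X(\mathbb C),\mathbb Z)$, and the hyperplane class in this basis,*
2. *bases of $\mathrm{NS}(X)$ and $T(X)$, and hence the Picard number,*
3. *a basis of the ring of Hodge endomorphisms of $T(X)$, and hence the field $E$.*

*Moreover, the stable Faltings height of the Kuga–Satake variety of $X$ and $|\mathrm{disc}\,\mathrm{NS}(X)|$ are at most $N^c$.*

The length $N$ is defined in 2.1. Every smooth projective surface over $K$ embeds in $\mathbb P^5_K$, so the case $r=5$ covers all K3 surfaces with a single exponent. Part 3 decides in polynomial time whether $X$ has real or complex multiplication. The exponent $c$ is very large, and we make no claim of practicality.

We establish (P2) and (P3) in the even Clifford algebra of the primitive cohomology, whose Hodge classes determine both $\mathrm{NS}(X)$ and $E$. For (P2) we apply the endomorphism estimates of Masser and Wüstholz to the Kuga–Satake variety, an idea which is already in [HKT]. For (P3) we turn an approximate relation into a Hecke correspondence which moves an algebraic point by a very small distance.

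Both arguments need a bound for the height of the Kuga–Satake variety. In a fixed family of surfaces such a bound follows from the functoriality of heights, but with constants that depend on the family. To obtain uniformity in the degree, we evaluate the height on one explicit Čech cocycle in $H^2(X,\mathcal O_X)$. This uses the known fact that the Hodge bundle of the Kuga–Satake variety is a power of the tautological bundle of the orthogonal Shimura variety (see e.g. [Hö, section 11]). At the bad primes we measure the cocycle against étale lattices, as in the heights of [Ka] and [PST]. No semistable model of $X$ is required.

In section 2 we fix the input and extract from it a 2-form, a cocycle, and a set of bad primes.

In section 3 we prove (P1).

In section 4 we recall the Kuga–Satake construction, and in section 5 we prove the height bound.

In section 6 we prove a Liouville inequality for approximate endomorphisms of abelian varieties.

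Section 7 contains the proof of the Main Theorem.

The appendix supplies the integration method used in section 3.

## 2. Equations, cocycles, and bad primes

**2.1.** The integer $r$ is fixed throughout. The input consists of:

* the minimal polynomial of an algebraic integer $\alpha\in\mathbb C$, with a rational rectangle isolating $\alpha$;
* homogeneous polynomials $f_1,\dots,f_s\in\mathbb Z[\alpha][x_0,\dots,x_r]$.

All polynomials are given by their full lists of coefficients, with integers in binary. We put $K=\mathbb Q(\alpha)$, $S=K[x_0,\dots,x_r]$, and $S_X=S/(f_1,\dots,f_s)$. We assume that $X=\operatorname{Proj}S_X$ is a smooth K3 surface. The length of the input is $N\ge2$.

We write $\mathrm{poly}$ for any quantity bounded by $N^c$, where $c$ depends only on $r$. Thus $s$, $\deg f_j$, $[K:\mathbb Q]$, and $\deg X$ are all $\le\mathrm{poly}$. An object has *polynomial size* if its bit length is $\le\mathrm{poly}$.

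**2.2.** The following standard tasks can be performed in polynomial time.

1. Linear algebra over $\mathbb Z$, $\mathbb Q$, and $K$, and lattice reduction [LLL].
2. In a fixed number of variables, quantifier elimination over $\mathbb R$ and cylindrical decomposition, with formulas for the cells [BPR, Chapters 11 and 14].
3. In a fixed number of variables, triangulation of a compact semi-algebraic set, with a formula for the graph of the homeomorphism on each simplex ([BPR, Theorem 5.43]; see [BB, Algorithm 1] for this form of the output).

All semi-algebraic formulas have integer coefficients. The number $\alpha$ enters through two additional quantified variables.

**Lemma 2.3.** *There is an explicit $m\le\mathrm{poly}$ with the following property. For $M=S_X$ and for $M=\Omega^2_{S_X/K}$, the natural maps from Koszul cohomology to local cohomology*
$$H^i(x_0^m,\dots,x_r^m;M)_0\longrightarrow H^i_{\mathfrak m}(M)_0$$
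*are bijective for all $i$. Here $\mathfrak m=(x_0,\dots,x_r)$.*

*Proof.* In a fixed number of variables, the regularity of a homogeneous ideal is bounded by an explicit polynomial in the degrees of its generators [BM, §3]. This applies to $S_X$.

For $M=\Omega^2_{S_X/K}$ we apply it to the square-zero extension $S\oplus M(1)$. This ring is finite over $S$. It is a quotient of a polynomial ring in $r+1+\binom{r+1}2$ variables by forms of degree $\le N+1$.

In both cases $M$ therefore has a finite free resolution by sums of modules $S(-a)$ with $0\le a\le m$, for some explicit $m\le\mathrm{poly}$. By the five lemma it suffices to treat $S(-a)$. Then both sides vanish unless $i=r+1$. In that degree the right side has as basis the monomials $x^e$ with all $e_j\le-1$ and $\sum e_j=-a$. The left side has as basis those which also satisfy $e_j\ge-m$, and this condition is automatic. ∎

**Proposition 2.4.** *One can compute in polynomial time*

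1. *a nonzero regular 2-form $\omega$ on $X$, given on each chart $x_i=1$ by a polynomial 2-form with coefficients in $\mathbb Z[\alpha]$;*
2. *forms $F_{ijk}\in\mathbb Z[\alpha][x_0,\dots,x_r]$ of degree $3m$ such that*
$$c_{ijk}=F_{ijk}/(x_ix_jx_k)^m$$
*is a Čech cocycle on $X$ whose class $\eta\in H^2(X,\mathcal O_X)$ is nonzero.*

*Proof.* We have $H^2(X,\mathcal O_X)=H^3_{\mathfrak m}(S_X)_0$.

For $M=\Omega^2_{S_X/K}$, contraction with the Euler field gives an exact sequence
$$0\to\Omega^2_X\to\widetilde M\to\Omega^1_X\to0.$$
Since $H^0(X,\Omega^1_X)=0$ and $M_0=0$, we get $H^0(X,\Omega^2_X)=H^1_{\mathfrak m}(M)_0$.

By Lemma 2.3, both groups are cohomology groups of explicit complexes of $K$-vector spaces. The terms of these complexes are sums of graded pieces of degree $\le(r+1)m$, and have presentations of polynomial size. Linear algebra produces nonzero classes, and we clear denominators. ∎

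**2.5.** Let $h\in\mathrm{NS}(X)$ be the primitive class of which the hyperplane class is a positive multiple. Write $h\cdot h=2d$, so that $2d$ divides $\deg X$. Let $\mathcal X$ be the Zariski closure of $X$ in $\mathbb P^r_{\mathcal O_K}$.

**Lemma 2.6.** *There is a positive multiple $b$ of $2d$, with $\log b\le\mathrm{poly}$, such that $(\mathcal X,h)$ is a primitively polarized K3 surface over $\mathcal O_K[1/b]$.*

*Proof.* On each chart $x_i=1$, the $f_j$ and the minors of order $r-2$ of their Jacobian matrix generate the unit ideal over $K$. The effective Nullstellensatz makes this a solvable linear system of polynomial size. Hence the ideal which they generate over $\mathbb Z[\alpha]$ contains a positive integer $b_i$ of polynomial size. Put $b=2d\prod_i b_i$.

The fibres of $\mathcal X$ have pure dimension 2, by flatness. Away from $b$ their tangent spaces have dimension $\le2$. So these fibres are smooth, and a smooth specialization of a K3 surface is a K3 surface.

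In characteristic $p\nmid b$, the class $h$ remains ample. It is not divisible by a prime $\ell\neq p$, by smooth proper base change. It is not divisible by $p$, because $p\nmid2d$. ∎

## 3. Periods

**Theorem 3.1.** *One can compute in polynomial time the Gram matrix of a basis of $H^2(X(\mathbb C),\mathbb Z)$ and the hyperplane class. The coordinates of $\omega$ in this basis can be computed to within $2^{-n}$ in time polynomial in $N$ and $n$. Furthermore $\omega\cdot\overline\omega\ge2^{-\mathrm{poly}}$.*

*Proof.* Embed $\mathbb P^r(\mathbb C)$ in the space of Hermitian matrices by $x\mapsto(x_i\overline x_j/|x|^2)$. Then $X(\mathbb C)$ is a compact semi-algebraic set in fixed dimension, and we triangulate it. Linear algebra gives a basis of $H^2$, simplicial cycles forming the dual basis of $H_2$, and the cup product. The sign of the fundamental class is fixed by the signature $(3,19)$.

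Let $\theta_{FS}$ be the Fubini–Study form, normalized to represent the hyperplane class. Integration over semi-algebraic simplices computes the de Rham pairing [Hu]. It therefore suffices to integrate each of the forms $\operatorname{Re}\omega$, $\operatorname{Im}\omega$, $\pi\theta_{FS}$ over one simplex $\varphi:\Delta\to X(\mathbb C)$ of dimension 2. The hyperplane class is then found by rounding.

Let $\Delta_i$ be the set of $t\in\Delta$ for which $x_i$ is the first coordinate of $\varphi(t)$ of maximal modulus. Then $\varphi(\Delta_i)$ lies in the polydisc $x_i=1$, $|x_j|\le1$. This polydisc has real coordinates $u_1,\dots,u_{2r}\in[-1,1]$. On it each of the three forms is a sum of terms $a\,du_k\wedge du_l$, where $a$ is semi-algebraic of polynomial size and $|a|\le2^{\mathrm{poly}}$.

Fix such a term and put $\Phi=(u_k,u_l)\circ\varphi$. Let $\Delta_i'$ be the set of interior points of $\Delta_i$ near which $\Phi$ is $C^1$ with nonzero Jacobian. By change of variables,
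$$\int_{\Delta_i}\varphi^*(a\,du_k\wedge du_l)=\int_{[-1,1]^2}\ \sum_{t\in\Delta_i',\ \Phi(t)=u}a(\varphi(t))\operatorname{sgn}\det D\Phi(t)\ du .$$

Let $Z$ be the set of triples $(u,t,z)$ with $t\in\Delta'_i$, $\Phi(t)=u$, and $z$ equal to the corresponding summand. It has a first order definition of polynomial size in a bounded number of variables, and its fibres over the $u$-plane are finite. Compute a cylindrical decomposition adapted to $Z$. Each cell in $Z$ is a graph over a cell of the $u$-plane, on which $z$ is a function of $u$. We extend these functions by zero, rescale, and integrate them by Proposition A.2.

Finally, $\omega\wedge\overline\omega/(\pi\theta_{FS})^2$ is a positive continuous function on $X(\mathbb C)$, because $\omega$ has no zeros. It is semi-algebraic of polynomial size. By quantifier elimination, its minimum is a root of a nonzero integer polynomial of polynomial size. So the minimum is $\ge2^{-\mathrm{poly}}$, and integrating gives the last assertion. ∎

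## 4. Kuga–Satake varieties

**4.1.** Let $L=h^\perp\subset H^2(X(\mathbb C),\mathbb Z)$, with the quadratic form $Q(v)=-\frac12v\cdot v$ of signature $(19,2)$. Let $C$ be its Clifford algebra over $\mathbb Z$, of rank $2g=2^{21}$, and let $C^+$ be the even part. We write $u\mapsto u^*$ for the anti-involution which fixes $L$. Elements of $C_{\mathbb R}$ act on $C_{\mathbb R}$ by left multiplication, and $\operatorname{Tr}$ denotes the trace of this action.

The element
$$J=\pm\,\frac{4\,(\operatorname{Re}\omega)(\operatorname{Im}\omega)}{\omega\cdot\overline\omega}\in C^+_{\mathbb R}\tag{1}$$
satisfies $J^2=-1$. It commutes with the vectors orthogonal to $\omega$ and anticommutes with $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. We choose the sign so that left multiplication
$$\kappa:L\to\operatorname{End}(C)$$
is a morphism of Hodge structures of weight 0, where $C_{\mathbb R}$ has the complex structure $J$. The sign plays no role in the algorithm.

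**4.2.** The lattice $L$ is isomorphic to $U^2\oplus E_8(-1)^2\oplus\langle-2d\rangle$. Choose $e_1,e_2$ in the two copies of $U$ with $Q(e_i)=-1$. For a suitable sign in $\delta=\pm e_1e_2$, the form
$$\psi(x,y)=\operatorname{Tr}(x\delta y^*)$$
polarizes the complex torus $A=C_{\mathbb R}/C$ [Huy, Chapter 4]. This is the Kuga–Satake variety. Its dimension $g$ does not depend on $d$.

There is an orthogonal basis of $L_{\mathbb Q}$ contained in $L$ whose first twenty vectors do not depend on $d$, and whose last vector has $Q=d$. The monomials in this basis show that the discriminants of $\operatorname{Tr}(xy)$ on $C$, $C^+$, and $L$ are $\le\mathrm{poly}$ in absolute value. Since $\delta$ is a unit of $C$, we also have $|\det\psi|\le\mathrm{poly}$.

Equip $C_{\mathbb R}$ with the inner product $\psi(Jx,y)$, and equip $\operatorname{End}(C_{\mathbb R})$ with the Hilbert–Schmidt norm. From $\psi(ux,y)=\psi(x,u^*y)$ it follows that the adjoint of $u\in C_{\mathbb R}$ is $u^\sharp=Ju^*J^{-1}$. Hence
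$$\|u\|^2=\operatorname{Tr}(uJu^*J^{-1}),\tag{2}$$
which does not involve $\delta$. Using an orthogonal basis of $L_{\mathbb R}$ that contains $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$, one sees that the Gram determinant of (2) on $C^+$ is the absolute value of the discriminant of $\operatorname{Tr}(xy)$. In particular it is $\ge1$.

**4.3.** Write $P$ for the primitive part of $H^2(X)(1)$ in any realization. We use the following known properties of the construction.

**Theorem 4.4** (Deligne, André, Rizov, Madapusi Pera). *The polarized variety $A$ has a model over a finite extension $K'\subset\mathbb C$ of $K$, with $[K':\mathbb Q]\le\mathrm{poly}$, such that the following hold.*

1. *The map $\kappa$ is an absolute Hodge cycle over $K'$. In particular it has Galois equivariant components $\kappa_p:P_{\mathbb Z_p}\to\operatorname{End}(T_pA)$ and a filtered component $\kappa_{dR}:P_{dR}\to\operatorname{End}(H_1^{dR}(A))$.*
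2. *At every finite place of $K'$, the de Rham comparison isomorphism takes $\kappa_p$ to $\kappa_{dR}$.*
3. *At places not dividing $b$, the variety $A$ has good reduction, and $\kappa_{dR}$ respects the de Rham lattices of the smooth models.*

*Proof.* See [MP, §§4–5], which builds on [De], [An], [Ri], and apply Lemma 2.6. For the use of Scholze's comparison isomorphism in 2, see also [IIK]. The field $K'$ only has to make $h$ the class of a line bundle, and to lift the moduli point to the orientation cover and then to the spin Shimura variety of level 3. The first step costs a degree $\le\deg X$. The others cost a degree bounded independently of $d$. ∎

We enlarge $K'$ by adjoining $A[15]$. Then $A$ is semistable, and still $[K':\mathbb Q]\le\mathrm{poly}$.

## 5. The height of the Kuga–Satake variety

**5.1.** Let $\mathcal A$ and $\mathcal A^\vee$ be the Néron models of $A$ and $A^\vee$. We have
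$$P_{dR}/F^0=H^2(X,\mathcal O_X),\qquad F^0H_1^{dR}(A)=(\operatorname{Lie}A^\vee)^*,\qquad H_1^{dR}(A)/F^0=\operatorname{Lie}A.$$
So the class $\eta$ of Proposition 2.4 defines a $K'$-linear map
$$\kappa(\eta):(\operatorname{Lie}A^\vee)^*\to\operatorname{Lie}A .$$
We will bound it at every place.

**5.2.** Fix a place of $K'$ above $p$, and let $O$ be the ring of integers of $\mathbb C_p$. Fix also a generator of $\mathbb Z_p(1)$, so that Tate twists can be omitted. The graded pieces of the de Rham comparison isomorphism give an inclusion
$$H^2(X,\mathcal O_X)\subset H^2(X_{\mathbb C_p},\mathbb Z_p)\otimes\mathbb C_p$$
and the Hodge–Tate sequence
$$0\to\operatorname{Lie}A\otimes\mathbb C_p\xrightarrow{\ \iota\ }T_pA\otimes\mathbb C_p\xrightarrow{\ \varpi\ }(\operatorname{Lie}A^\vee)^*\otimes\mathbb C_p\to0 .$$
The class $\eta$ is primitive, and Theorem 4.4, 2. gives
$$\kappa_p(\eta)=\iota\circ\kappa(\eta)\circ\varpi.\tag{3}$$

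**Lemma 5.3.** *We have*

1. $p\eta\in P_{\mathbb Z_p}\otimes O$,
2. $p^2(\operatorname{Lie}\mathcal A^\vee)^*\otimes O\subset\varpi(T_pA\otimes O)$,
3. $p^2\,\iota^{-1}(T_pA\otimes O)\subset\operatorname{Lie}\mathcal A\otimes O$.

*Proof.* 1. The inclusion in 5.2 is induced by $\mathcal O\to\widehat{\mathcal O}$ on the pro-étale site of the rigid space $X_{\mathbb C_p}$. Cover this space by the affinoids
$$U_i=\{|x_j|\le|x_i|\text{ for all }j\}.$$
On $U_i\cap U_j\cap U_k$ we have $|c_{ijk}|\le1$. So $\eta$ comes from $H^2(X_{\mathbb C_p},\widehat{\mathcal O}^+)$.

By the primitive comparison theorem [Sc1, Theorem 5.1 and the proof of Theorem 8.4], the cokernel of
$$H^2(X_{\mathbb C_p},\mathbb Z_p)\otimes O\to H^2(X_{\mathbb C_p},\widehat{\mathcal O}^+)$$
is killed by the maximal ideal of $O$, in particular by $p$. Since $P_{\mathbb Z_p}$ is saturated, the claim follows.

2. For every smooth rigid space $Z$ over $\mathbb C_p$ there is a functorial map
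$$H^1(Z,\mathbb Z_p(1))\to H^0(Z,\Omega^1)$$
which sends the Kummer class of a unit $t$ to $dt/t$ [Sc2, Proposition 3.23, Lemma 3.24]. Up to sign, $\varpi$ is this map for $Z=A^\vee$.

Let $G$ be the $p$-divisible group of the formal group of $\mathcal A^\vee$. It exists because $A$ is semistable. By the Weil pairing, an element $\lambda\in T_pA$ defines a homomorphism $G\to\mu_{p^\infty}$ over $O$. Every such homomorphism arises in this way, because $T_pG$ is saturated in $T_pA^\vee$. On the generic fibre of the formal group, the torsor $\lambda$ is the pullback of the Kummer torsor. Hence $\varpi(\lambda)=\pm\lambda^*(dt/t)$.

By a theorem of Fargues [Fr], the $O$-span of these forms contains $p^2(\operatorname{Lie}G)^*\otimes O$, for every $p$-divisible group $G$ over $O$.

3. Up to sign, $\iota$ is the transpose of the map $\varpi$ for $A^\vee$ under the Weil pairing. So 3. follows from 2. applied to $A^\vee$. ∎

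**Theorem 5.4.** *The stable Faltings height satisfies $h_F(A)\le\mathrm{poly}$.*

*Proof.* Consider
$$\det\kappa(\eta)\in\det\operatorname{Lie}A\otimes\det\operatorname{Lie}A^\vee.$$
We give this line the integral structure of the Néron models and the duals of the Faltings metrics. We show below that $\det\kappa(\eta)\ne0$. Since $h_F(A^\vee)=h_F(A)$, we then have
$$2h_F(A)=\frac1{[K':\mathbb Q]}\sum_v[K'_v:\mathbb Q_v]\log\|\det\kappa(\eta)\|_v .\tag{4}$$

*Finite places not dividing $b$.* By flatness, $(c_{ijk})$ is a cocycle on $\mathcal X$. Since $2d$ is invertible, $\eta$ lifts to the primitive de Rham lattice. By Theorem 4.4, 3., the map $\kappa(\eta)$ is integral. So these places contribute at most 0 to (4).

*Places above $p\mid b$.* Let $y\in(\operatorname{Lie}\mathcal A^\vee)^*$. By Lemma 5.3, 2., we can write $p^2y=\varpi(\lambda)$ with $\lambda\in T_pA\otimes O$. By (3) and Lemma 5.3, 1.,
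$$\iota\bigl(p^3\kappa(\eta)y\bigr)=\kappa_p(p\eta)\lambda\in T_pA\otimes O .$$
By Lemma 5.3, 3., the vector $p^5\kappa(\eta)y$ is integral. Together these places contribute at most $5g\log b$.

*Archimedean places.* Fix an embedding of $K'$ in $\mathbb C$. We ignore powers of $2\pi$ and other factors that depend only on $g$.

By Theorem 4.4, 1., the map $\kappa$ is a morphism of Hodge structures for this embedding too. It still satisfies $\kappa(v)^2=Q(v)$, and $\kappa(v)$ is still self-adjoint for $\psi$. View $\eta$ as a class of type $(-1,1)$. The Hermitian adjoint of $\kappa(\eta)$ is then $-\kappa(\overline\eta)$, and
$$-\kappa(\overline\eta)\kappa(\eta)-\kappa(\eta)\kappa(\overline\eta)=\eta\cdot\overline\eta>0 .$$
The operator $\kappa(\overline\eta)$ kills $H^{0,-1}$. Therefore $\kappa(\eta):H^{0,-1}\to H^{-1,0}$ is $(\eta\cdot\overline\eta)^{1/2}$ times an isometry. In particular its determinant is nonzero.

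The period lattices of $A$ and $A^\vee$ are dual, so their covolumes cancel in the product of the two Faltings metrics. Hence
$$\|\det\kappa(\eta)\|=(\eta\cdot\overline\eta)^{g/2}.$$

To bound this, fix a smooth partition of unity $(\chi_i)$ on $\mathbb P^r(\mathbb C)$, with $\chi_i$ supported where $2|x_i|\ge\max_j|x_j|$. A Dolbeault representative of $\eta$ is
$$\theta=\pm\sum_{i,j,k}\chi_i\,c_{ijk}\,\overline\partial\chi_j\wedge\overline\partial\chi_k .$$
All conjugates of the coefficients of $F_{ijk}$ are $\le2^{\mathrm{poly}}$, and $m\le\mathrm{poly}$. So $|\theta|\le2^{\mathrm{poly}}$ pointwise in the Fubini–Study metric. The harmonic representative minimizes the $L^2$-norm, which gives
$$\eta\cdot\overline\eta\le\int\theta\wedge\overline\theta\le2^{\mathrm{poly}}\deg X .$$

Inserting the three estimates in (4) proves the theorem. ∎

## 6. Hecke correspondences and a Liouville inequality

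**6.1.** In this section $B$ is any principally polarized abelian variety of dimension $g$ over a number field $k\subset\mathbb C$. Let $D\ge2$ be an integer with $[k:\mathbb Q]\le D$ and $h_F(B)\le D$. The letter $c$ denotes constants that depend only on $g$.

Let $\Lambda=H_1(B(\mathbb C),\mathbb Z)$, with its unimodular symplectic form $\psi$ and complex structure $J$. We use the inner product $\psi(Jx,y)$ and the Hilbert–Schmidt norm. The adjoint with respect to $\psi$ is written $u^\dagger$. Note that $\|u^\dagger\|=\|u\|$ and $J^\dagger=-J$.

**Theorem 6.2** (Masser, Masser–Wüstholz).

1. *Every nonzero vector of $\Lambda$ has length $\ge D^{-c}$.*
2. *The discriminant of $\operatorname{End}(B_{\mathbb C})$ for the form $\operatorname{Tr}(uu^\dagger)=\|u\|^2$ is $\le D^c$.*

*Proof.* The first part is the matrix lemma [Au]. The second is the main theorem of [MW], with the dependence on the degree as explained there; see also [GR]. ∎

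**Corollary 6.3.**

1. *$\operatorname{End}(B_{\mathbb C})\otimes\mathbb Q$ is spanned by endomorphisms of norm $\le D^c$.*
2. *Every nonzero $u\in\operatorname{End}_{\mathbb Z}(\Lambda)$ has $\|u\|\ge D^{-c}$.*

*Proof.* For a nonzero endomorphism, $\|u\|^2$ is a positive integer. So 1. follows from Minkowski's second theorem.

The lattice $\Lambda$ has covolume 1. By the same theorem and 6.2, 1., it contains a $\mathbb Q$-basis of vectors of length $\le D^c$. A nonzero $u$ maps one of them to a nonzero vector of $\Lambda$, which gives 2. ∎

**Theorem 6.4.** *Let $u\in\operatorname{End}_{\mathbb Z}(\Lambda)$ with $\|u\|\le D$ and $uJ\neq Ju$. Then*
$$\|uJ-Ju\|\ge\exp(-D^c).$$

*Proof.* Put $\varepsilon=\|uJ-Ju\|$. We may assume that $\varepsilon$ is smaller than any given constant depending on $g$.

We work on $\Lambda^2=\Lambda\oplus\Lambda$, with the form $\psi\oplus\psi$ and the complex structure $J_2=J\oplus J$. The integral operator
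$$\xi(x,y)=(uy,-u^\dagger x)$$
satisfies $\xi^\dagger=-\xi$, $\|\xi\|\le2D$, and $\|[\xi,J_2]\|=\sqrt2\,\varepsilon$. Put $t=4D$. The Cayley transform
$$\gamma=(t+\xi)(t-\xi)^{-1}$$
is a rational symplectic transformation, and
$$[\gamma,J_2]=2t\,(t-\xi)^{-1}[\xi,J_2]\,(t-\xi)^{-1}.$$
The operator norms of $(t-\xi)^{-1}$ and $\gamma^{-1}$ are at most $2/t$ and $3$. Hence $J'=\gamma J_2\gamma^{-1}$ satisfies
$$0<\|J'-J_2\|\le6\varepsilon.$$
So $J_2$ and $J'$ are distinct points of the Siegel space $\mathfrak H_{2g}$, at invariant distance $\le c\varepsilon$. Let $z$ and $z'$ be their images in $\Gamma(3)\backslash\mathfrak H_{2g}$.

*Case $z=z'$.* Then $J'=\beta J_2\beta^{-1}$ for some $\beta\ne1$ in $\Gamma(3)$. For $0\le j\le1/\varepsilon$, the element $\beta^j$ moves $J_2$ by a distance $\le c$, and therefore $\|\beta^j\|\le c$. These powers are distinct, because $\Gamma(3)$ is torsion free. By Corollary 6.3, 2., applied to $B^2$, their mutual distances are $\ge D^{-c}$. Comparing volumes gives $1/\varepsilon\le D^c$.

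*Case $z\neq z'$.* Let $B'$ be the principally polarized variety defined by $(\Lambda^2,J')$. Put $q=|\det(t-\xi)|\le D^c$. Then $q\gamma$ is an isogeny $B^2\to B'$ of degree $q^{4g}$ which multiplies the polarization by $q^2$.

Consequently $z$ and $z'$ are defined over $k(B[3q^2])$, a field of degree $\le D^c$. By Faltings's isogeny lemma,
$$h_F(B')\le2h_F(B)+2g\log q.$$

Fix a projective embedding, over $\mathbb Q(\zeta_3)$, of the Baily–Borel compactification of $\Gamma(3)\backslash\mathfrak H_{2g}$. The Weil height of a point is at most $c\max(1,h_F)$ [Fa, §3]. So $z$ and $z'$ have height $\le D^c$. By Liouville's inequality, their Fubini–Study distance is $\ge\exp(-D^c)$.

On the other hand, $\Gamma(3)\backslash\mathfrak H_{2g}$ is hyperbolically embedded in its compactification [KO], [Bo]. This means that the map from $\mathfrak H_{2g}$ to projective space is Lipschitz. So the same distance is $\le c\varepsilon$. ∎

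## 7. The Néron–Severi lattice and the endomorphism field

**7.1.** We return to the K3 surface. The object which the algorithm computes first is the lattice of Hodge classes in the even Clifford algebra,
$$W=\{u\in C^+\mid uJ=Ju\}.$$
The next proposition gives (P2) and (P3) for $W$.

**Proposition 7.2.**

1. *$W_{\mathbb Q}$ is spanned by elements of $W$ of norm $\le\mathrm{poly}$. The same holds for $\mathrm{NS}(X)\cap L$ in place of $W$.*
2. *For every $c_1$ there is a $c_2$, depending only on $c_1$ and $r$, with the following property. If $u\in C^+\setminus W$ and $\|u\|\le N^{c_1}$, then $\|uJ-Ju\|\ge\exp(-N^{c_2})$.*

*Proof.* Choose a lattice $\Lambda\supset C$ which is unimodular for $\psi$. Its index is $\nu=|\det\psi|^{1/2}\le\mathrm{poly}$.

The principally polarized variety $B=C_{\mathbb R}/\Lambda$ is defined over $K'(A[\nu])$, a field of degree $\le\mathrm{poly}$. It satisfies
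$$h_F(B)\le h_F(A)+\tfrac12\log\nu.$$
By Theorem 5.4, section 6 applies to $B$ with $D\le\mathrm{poly}$. For $u\in C^+$ the operator $\nu u$ preserves $\Lambda$. Enlarging $D$ if necessary, we obtain 2. from Theorem 6.4.

For 1., let $\mathrm{pr}:\operatorname{End}(C_{\mathbb R})\to C^+_{\mathbb R}$ be the orthogonal projection. It commutes with conjugation by $J$. Since $C^+_{\mathbb R}$ is stable under $\sharp$, it is also the orthogonal projection for the bilinear trace form.

Let $\phi\in\operatorname{End}(B_{\mathbb C})$. Then $\nu\phi$ preserves $C$, so
$$\operatorname{Tr}\bigl(\nu\,\mathrm{pr}(\phi)\,u\bigr)=\operatorname{Tr}(\nu\phi u)\in\mathbb Z\qquad\text{for all }u\in C^+.$$
Let $\nu'$ be the discriminant of the trace form on $C^+$. Then $\nu\nu'\,\mathrm{pr}(\phi)$ lies in $W$, and its norm is $\le\nu|\nu'|\,\|\phi\|$.

Now $W\subset\operatorname{End}(B_{\mathbb C})\otimes\mathbb Q$, and $\mathrm{pr}$ is the identity on $W$. So 1. follows from Corollary 6.3, 1.

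The same argument applies with $L$ in place of $C^+$, because $\mathrm{NS}(X)\cap L$ is the set of $v\in L$ which commute with $J$. ∎

Identify $\bigwedge^2L_{\mathbb Q}$ with the span of the commutators $vw-wv$ in $C^+_{\mathbb Q}$. It acts on $L_{\mathbb Q}$ by commutators, and this identifies it with $\mathfrak{so}(L_{\mathbb Q})$.

**Lemma 7.3.** *Let $\mathfrak g$ be the set of elements of $\bigwedge^2L_{\mathbb Q}$ which commute with $W$. Then $\mathrm{NS}(X)\cap L$ is the set of vectors of $L$ killed by $\mathfrak g$. The field $E$ is the commutant of $\mathfrak g$ in $\operatorname{End}(T(X)_{\mathbb Q})$.*

*Proof.* The space $\mathfrak g$ is defined by rational linear equations which $J$ satisfies. So $J\in\mathfrak g_{\mathbb R}$. The eigenspaces of $\operatorname{ad}J$ on $L_{\mathbb C}$ are the three Hodge components. Hence a vector killed by $\mathfrak g$ is a Hodge class, and an endomorphism commuting with $\mathfrak g$ respects the Hodge structure. It remains to show that $\mathfrak g$ kills $V=(\mathrm{NS}(X)\cap L)_{\mathbb Q}$ and commutes with $E$.

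By [Za], the self-adjoint elements of $E$ form a totally real field $E_0$. Either $E=E_0$, or $E=E_0(a)$ with $a$ skew-adjoint. The eigenspaces $T_\sigma$ of $E_0$ give an orthogonal decomposition
$$L_{\mathbb R}=V_{\mathbb R}\oplus\bigoplus_\sigma T_\sigma .$$

Let $\mathfrak s\subset\bigwedge^2L_{\mathbb Q}$ consist of the elements which kill $V$ and commute with $E_0$. Then $\mathfrak s_{\mathbb R}=\bigoplus_\sigma\bigwedge^2T_\sigma$, and this space contains $J$. Let $R\subset C^+_{\mathbb Q}$ be the unital algebra generated by $\mathfrak s$. Then $R_{\mathbb R}=\bigotimes_\sigma C^+(T_\sigma)$ is semisimple.

The centralizer of $R$ commutes with $J$, so it lies in $W_{\mathbb Q}$. The algebra $C^+_{\mathbb Q}$ is central simple, because $L$ has odd rank. The double centralizer theorem therefore gives $\mathfrak g\subset R$.

Take an orthogonal basis adapted to the decomposition. Then $R_{\mathbb R}$ is spanned by the monomials with no factor from $V$ and an even number of factors from each $T_\sigma$. Hence $R\cap\bigwedge^2L_{\mathbb Q}=\mathfrak s$, and so $\mathfrak g\subset\mathfrak s$.

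Finally, suppose $E=E_0(a)$, and extend $a$ by zero on $V$. The result is an element of $\bigwedge^2L_{\mathbb Q}$ which commutes with $J$. It lies in $W_{\mathbb Q}$, so $\mathfrak g$ commutes with it. ∎

**Main Theorem 7.4.** *Fix $r\ge3$. There are a constant $c$ and a deterministic algorithm which, for every input as in 2.1, computes in at most $N^c$ bit operations*

1. *the Gram matrix of a basis of $H^2(X(\mathbb C),\mathbb Z)$, and the hyperplane class in this basis,*
2. *bases of $\mathrm{NS}(X)$ and $T(X)$, and hence the Picard number,*
3. *a basis of the ring of Hodge endomorphisms of $T(X)$, and hence the field $E$.*

*Moreover, $h_F(A)\le N^c$ and $|\mathrm{disc}\,\mathrm{NS}(X)|\le N^c$.*

*Proof.* The bound for $h_F(A)$ is Theorem 5.4. For $v\in\mathrm{NS}(X)\cap L$ we have $\|v\|^2=2g\,Q(v)$. So by Proposition 7.2, 1., the class $h$ together with vectors satisfying $Q(v)\le\mathrm{poly}$ spans a sublattice of finite index in $\mathrm{NS}(X)$. This bounds the discriminant.

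We now describe the algorithm. The exponents in Proposition 7.2 depend only on $r$, and are built into it.

STEP 1: **The Hodge structure.** Theorem 3.1 gives the output 1. From it we compute $h$, a basis of $L$, and the multiplication table of $C$ in the associated monomial basis. The rank $g$ of $C^+$ is a constant.

By (1) and the lower bound for $\omega\cdot\overline\omega$, the coordinates of $J$ are $\le2^{\mathrm{poly}}$. They can be computed to any polynomial number of digits in polynomial time.

STEP 2: **A quadratic form which detects $W$.** Let $R_0\le\mathrm{poly}$ be an integer bound for the norms in Proposition 7.2, 1., and put $R_1=2^gR_0$. By Proposition 7.2, 2., we can write down an integer $\mu\le2^{\mathrm{poly}}$ such that
$$\mu\|uJ-Ju\|>R_1\qquad\text{for all }u\in C^+\setminus W\text{ with }\|u\|\le R_1 .$$
Define
$$q(u)=\|u\|^2+\mu^2\|uJ-Ju\|^2 .$$
Then every $u\in C^+$ with $q(u)\le R_1^2$ lies in $W$.

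By 4.2, the Gram matrix of $\|\cdot\|^2$ has entries $\le2^{\mathrm{poly}}$ and determinant $\ge1$. So its eigenvalues are $\ge2^{-\mathrm{poly}}$, and the same holds for $q$. Using (2) and STEP 1, we can therefore compute in polynomial time a rational quadratic form $q'$ with
$$\tfrac12q\le q'\le2q.$$

STEP 3: **Lattice reduction.** Compute an LLL-reduced basis $u_1,\dots,u_g$ of $(C^+,q')$. Let $w$ be the rank of $W$.

The lattice $W$ contains $w$ independent vectors with $q'\le2R_0^2$. By [LLL, (1.12)], it follows that $q'(u_j)\le2^gR_0^2$ for $j\le w$.

Conversely, any $u_j$ with $q'(u_j)\le2^gR_0^2$ has $q(u_j)\le R_1^2$, and so lies in $W$.

Hence the $u_j$ with $q'(u_j)\le2^gR_0^2$ are exactly $w$ in number, and they form a basis of $W$.

STEP 4: **Linear algebra.** Compute $\mathfrak g$ from $W$. By Lemma 7.3 its kernel on $L$ is $\mathrm{NS}(X)\cap L$. Adjoining $h$ and saturating gives $\mathrm{NS}(X)$, and the orthogonal complement is $T(X)$.

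The integral endomorphisms of $T(X)$ which commute with $\mathfrak g$ form the ring required in 3. The field $E$ is totally real if they are all self-adjoint, and is a CM field otherwise. ∎

**Remark 7.5.** The Kuga–Satake variety occurs only in the proof of correctness. In contrast to [HKT], the algorithm never constructs equations for it. The output describes $\mathrm{NS}(X)$ as a sublattice of cohomology. It does not include equations for generating curves or the action of the Galois group.

## A. Lemmas on numerical integration

Lairez, Mezzarobba, and Safey El Din [LMS] compute the volume of a fixed semi-algebraic set in time essentially linear in the number of digits. In section 3 we need the time to be polynomial in the length of the defining formula as well. We obtain this by cutting the domain where a high derivative changes sign, a device familiar from the parametrizations of Yomdin and Gromov.

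**Lemma A.1.** *Given $n\ge1$, one can compute in time polynomial in $n$ an integer $\rho=O(n)$ and finitely many rational numbers $t_i\in(0,1)$ and $w_i$ with the following property. If $f:(0,1)\to[-1,1]$ is of class $C^\rho$ and $f^{(\rho)}$ does not change sign, then*
$$\Bigl|\int_0^1f-\sum_iw_if(t_i)\Bigr|\le2^{-n}.$$

*Proof.* First let $F$ be a function with the same properties on $[-1,1]$. By the formula of Rodrigues, the $\rho$-th derivative of $(1-s^2)^\rho$ is $\pm2^\rho\rho!$ times a Legendre polynomial, and that polynomial is bounded by 1. Integrating by parts $\rho$ times gives
$$\int_{-1}^1|F^{(\rho)}(s)|\,(1-s^2)^\rho\,ds\le2^{\rho+1}\rho!\,.$$
On $I=[-\frac18,\frac18]$ we have $1-s^2\ge\frac34$, so
$$\int_I|F^{(\rho)}|\le2\,(8/3)^\rho\rho!\,.$$
By Taylor's formula, $F$ differs on $I$ from a polynomial of degree $<\rho$ by at most $16\rho\,3^{-\rho}$.

Take $\rho$ equidistant nodes in $I$, including the end points. The $j$-th Lagrange polynomial is bounded on $I$ by $\binom{\rho-1}j$. So interpolation at these nodes has norm $\le2^{\rho-1}$. Hence $F$ differs on $I$ from its interpolating polynomial by at most $16\rho\,(2/3)^\rho$. Choose $\rho$ so that this is $\le2^{-n-1}$.

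Now divide each interval $[2^{-j-1},2^{-j}]$, for $1\le j\le n+1$, into eight equal parts. Do the same for the mirror images of these intervals under $t\mapsto1-t$. For each part, the concentric closed interval of eight times its length lies in $(0,1)$. So the estimate above applies after an affine change of variable.

We integrate the interpolating polynomials over the parts. The error is at most $2^{-n-1}$, and the rest of $(0,1)$ has length $2^{-n-1}$. ∎

**Proposition A.2.** *Fix $k$. Given a quantifier-free formula for the graph of a function $f:[0,1]^k\to[-1,1]$, one can compute $\int f$ to within $2^{-n}$ in time polynomial in $n$ and in the length of the formula.*

*Proof.* We use induction on $k$. For $k=0$ the task is to approximate a real algebraic number.

For $k\ge1$ write the variables as $(x,y)\in\mathbb R^{k-1}\times\mathbb R$, and let $z$ be the value of $f$. Let $H(x,y,z)$ be the square-free part of the product of the nonzero polynomials in the formula. The graph has empty interior, so $H$ vanishes on it.

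Take $\rho$, $t_i$, $w_i$ from Lemma A.1. Define $H_1=-H_y$ and
$$H_{j+1}=H_z\,(H_z\,\partial_yH_j-H_y\,\partial_zH_j)-(2j-1)\,H_j\,(H_zH_{yz}-H_yH_{zz}).$$
On any branch of $H=0$ with $H_z\ne0$, implicit differentiation gives
$$\partial_y^jz=H_j/H_z^{2j-1}.$$
The polynomial $H_\rho$ is computed in polynomial time.

Compute a cylindrical decomposition of $\mathbb R^{k+1}$ adapted to the graph, to $H_z$, and to $H_\rho$. Up to a null set, the cube is the disjoint union of polynomially many open cells
$$\{(x,y)\mid x\in U,\ a(x)<y<b(x)\}.$$
Over such a cell the graph is a single section. Since $H$ is square-free, $H_z$ does not vanish identically on this section, and so it vanishes nowhere on it. Thus $f$ is analytic on the cell, and $\partial_y^\rho f$ has constant sign there.

For each cell define
$$f_i(x)=(b(x)-a(x))\,f\bigl(x,\ a(x)+t_i(b(x)-a(x))\bigr)\qquad(x\in U),$$
and extend it by zero to $[0,1]^{k-1}$. By Lemma A.1, the integral of $f$ over the cell differs from $\sum_iw_i\int f_i$ by at most $2^{-n}$ times the volume of the cell.

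Each $f_i$ takes values in $[-1,1]$. Its graph has a first order definition of polynomial length in a bounded number of variables. We eliminate the quantifiers and apply the induction hypothesis to each $f_i$ separately. Polynomially many additional digits absorb the number of terms and the size of the weights, so the total error is $\le2^{1-n}$. Replacing $n$ by $n+1$ gives the stated precision. The depth $k$ of the recursion is fixed, so the total time is polynomial. ∎
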